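\documentclass[10pt,twoside,a4paper]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\frow}{{}^\frown }
\newcommand{\len}{\operatorname{len}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\Clop}{\operatorname{Clop}}
\newcommand{\zl}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}

\begin{document}

\title[A homogeneous monolithic Boolean space]{A homogeneous monolithic
Boolean space which is not first countable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact space is monolithic if the closure of every infinite set $D$ has
weight at most $|D|$. Homogeneous monolithic compact spaces of countable
tightness are known to be first countable.

We show in ZFC that the assumption on the tightness cannot be dropped:
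there is a homogeneous monolithic Boolean space which has $\omega_1+1$ as
a retract.

Dually, there is a homogeneous Boolean algebra $B$ such that
\begin{itemize}
\item[(i)] the automorphisms of $B$ act transitively on its ultrafilters,
\item[(ii)] every $\sigma$-centered quotient of $B$ is countable, and
\item[(iii)] no ultrafilter of $B$ is countably generated.
\end{itemize}

The proof rests on a homogeneity criterion for Boolean spaces that needs
no points of countable character.
\end{abstract}

\maketitle

\section{Introduction}
All spaces in this article are Hausdorff. A space is {\em homogeneous} if
its autohomeomorphisms act transitively on it, and it is {\em Boolean} if
it is compact and zero-dimensional. The algebra $\Clop(X)$ of clopen
subsets of a Boolean space $X$ is {\em homogeneous} if all nonempty clopen
subsets of $X$ are homeomorphic.

There are two classical sources of homogeneous Boolean spaces. One is the
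formation of large products such as $2^\kappa$. The other is first
countability, which allows one to assemble a homeomorphism from countably
many clopen pieces. The second method accounts for the lexicographic cubes
of Maurice \cite{maurice} and for the examples of Geschke and Shelah
\cite{gs}, who extended results of Motorov. One would like to know how much
room there is between the two. Does homogeneity force first countability
once all traces of uncountable products are excluded?

A strong way of excluding them is to require that the space is
{\em monolithic}, i.e., that the closure of every infinite set $D$ has
weight at most $|D|$. In a monolithic compact space all separable
subspaces are metrizable, so no closed subspace maps onto
$[0,1]^{\omega_1}$. Eberlein compacta, Corson compacta and compact ordinal
spaces are monolithic. Van Mill \cite{eberlein} constructed a homogeneous
Eberlein compactum which is not metrizable. It is first countable, and it
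has to be. Indeed, by a theorem of Arhangel'ski\u\i\ \cite{arh78}, a
compact space of countable tightness has a nonempty $G_\delta$-set inside
the closure of a countable set. Hence every homogeneous monolithic compact
space of countable tightness is first countable.

This leaves the question whether {\em every} homogeneous monolithic
compact space is first countable. To the best of our knowledge the
question is due to Arhangel'ski\u\i, and not even a consistent
counterexample was known (see \cite{arh87} and \cite{avm} for surveys of
this area). We answer it in ZFC.

\begin{thm}\label{main}
There is a monolithic Boolean space $X$ such that $X$ and $\Clop(X)$ are
homogeneous and $\omega_1+1$ is a retract of $X$. In particular, $X$ has
uncountable tightness and no point of countable character.

The space $X$ has character $\aleph_1$ and countable $\pi$-character. Its
size and its cellularity are $2^{\aleph_1}$.
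\end{thm}

The character is the least possible for a counterexample, and by the
\v Cech--Posp\'\i\v sil theorem so is the size. Countable $\pi$-character
is unavoidable, since by \v Sapirovski\u\i's theorem \cite{sap} a compact
space which does not map onto $[0,1]^{\omega_1}$ has a point of countable
$\pi$-character. Now homogeneous compact spaces satisfy
$|X|\leq w(X)^{\pi\chi(X)}$ (see \cite{power}). So if
$2^{\aleph_0}<2^{\aleph_1}$, then every counterexample has weight above
$2^{\aleph_0}$. Under this assumption even the cellularity of our space
exceeds $2^{\aleph_0}$, the bound in van Douwen's problem (see \cite{avm}).
This is a by-product; our concern is monolithicity.

The closest earlier construction is due to van Mill \cite{character}, with
a zero-dimensional version by Hart and Ridderbos \cite{hr}. They use
Fedorchuk's method of resolutions \cite{fedorchuk} to replace each point of
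the Cantor set by a compact group of weight $\aleph_1$. The resulting
spaces are homogeneous under MA+$\neg$CH and not homogeneous under CH.
They are separable and nonmetrizable, and hence not monolithic.

Our space is also a kind of resolution over the Cantor set, but its fibers
are not homogeneous. They are copies of a tree $F$ of transfinite words,
any two points of which look alike up to a $\sigma$-compact summand. In
Section~2 we show that this difference disappears if the space near each
fiber resembles an Alexandroff duplicate of the fiber. The difficulty is
to have this structure at all fibers at once while keeping separable
subspaces metrizable. This is done in Section~3. As in the lexicographic
cubes of \cite{maurice} and \cite{gs}, the self-similarity we need comes
from indecomposable ordinals. The proofs use only elementary topology.

\section{A criterion for homogeneity}
We write $\oplus$ for topological sums. A sequence of sets
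{\em converges} to a point $y$ if every neighborhood of $y$ includes all
but finitely many of them. If pairwise disjoint nonempty clopen sets
$T_n\subseteq Y$, $n\in\omega$, converge to $y$, then their union is a
clopen subset of $Y\setminus\{y\}$. Recall that for compact $Y$ and $Y'$,
a homeomorphism from $Y\setminus\{y\}$ onto $Y'\setminus\{y'\}$ extends to
a homeomorphism of the pointed spaces $(Y,y)$ and $(Y',y')$.

We start with a variant of the absorption argument in
\cite[Lemma 2.2]{gs}.

\begin{lemma}\label{absorb}
Let $Y$ be a Boolean space.
\begin{itemize}
\item[a)] If a space $L$ has a clopen subset homeomorphic to
$\omega\times Y$, and $R$ is a sum of countably many clopen subsets of $Y$,
then $L\oplus R\cong L$.
\item[b)] Suppose that every nonempty open subset of $Y$ includes a clopen
copy of $Y$ and that some sequence of pairwise disjoint nonempty clopen
sets converges to a point. Then $\Clop(Y)$ is homogeneous.
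\end{itemize}
\end{lemma}

\begin{proof}
For clopen $A\subseteq Y$ we have
$\omega\times Y=(\omega\times A)\oplus(\omega\times(Y\setminus A))
\cong(\omega\times Y)\oplus A$. Since $\omega\times Y$ is a sum of
$\aleph_0$ copies of itself, a) follows.

For b), we can shrink the given sets to copies of $Y$. Let $y$ be their
limit. By a), $(Y\setminus\{y\})\oplus A\cong Y\setminus\{y\}$, and hence
$Y\oplus A\cong Y$, for all clopen $A\subseteq Y$. Every nonempty clopen
subset of $Y$ is homeomorphic to such a space $Y\oplus A$.
\end{proof}

Let $C$ be the compact group $2^\omega$. For $c\in C$ and $m\in\omega$ put
$$O_m(c):=\{c'\in C:c'\restriction m=c\restriction m\}
\quad\mbox{and}\quad Z_m(c):=O_m(c)\setminus O_{m+1}(c).$$
Let $Z\subseteq C$ be nonempty and clopen. A {\em space over $Z$} is a
Boolean space $Y$ together with a continuous map onto $Z$, which is always
denoted by $q$. A homeomorphism between two such spaces is {\em over $Z$}
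if it commutes with $q$. For $Z'\subseteq Z$ let $Y|Z':=q^{-1}[Z']$.

The next definition describes a version of the Alexandroff duplicate in
which each point receives $\aleph_0$ copies of a space $P$.

\begin{defn}
Let $Y$ and $P$ be spaces over $Z$ and let $H$ be a Boolean space. A
continuous map $f:Y\to H$ is a {\em $P$-twinning} if there is a family
$\mathcal U$ of pairwise disjoint clopen subsets of $Y$, called
{\em pieces}, such that
\begin{itemize}
\item[(T1)] every piece is homeomorphic to $P$ over $Z$,
\item[(T2)] $f$ is constant on every piece, and each point of $H$ is the
value of $f$ on exactly $\aleph_0$ pieces, and
\item[(T3)] $(q,f)$ maps $Y\setminus\bigcup\mathcal U$ bijectively onto
$Z\times H$.
\end{itemize}
\end{defn}

In this situation, if $Z'\subseteq Z$ and $V\subseteq H$ are nonempty and
clopen, then $f$ restricts to a $P|Z'$-twinning $Y|Z'\to H$ and to a
$P$-twinning $f^{-1}[V]\to V$.

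\begin{lemma}\label{unique}
Let $f:Y\to H$ and $f':Y'\to H'$ be $P$-twinnings and let
$\varphi:H\to H'$ be a homeomorphism. Then there is a homeomorphism
$g:Y\to Y'$ over $Z$ with $f'\circ g=\varphi\circ f$.
\end{lemma}

\begin{proof}
For each $y\in H$, match the pieces of $Y$ with value $y$ with the pieces
of $Y'$ with value $\varphi(y)$, and let $g$ be a homeomorphism over $Z$
between matched pieces. Outside the pieces, $g$ is determined by (T3) and
the equations $q\circ g=q$ and $f'\circ g=\varphi\circ f$. This defines a
bijection. The maps $q$ and $f'$ together with the clopen subsets of the
pieces separate the points of $Y'$. By compactness they generate its
topology. Hence $g$ is continuous.
\end{proof}

\begin{defn}
A Boolean space $F$ is {\em nearly homogeneous} if there are closed sets
$E_y\subseteq F$, $y\in F$, such that $y\in E_y$, the set
$E_y\setminus\{y\}$ is open, $F\setminus E_y$ is $\sigma$-compact, and the
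pointed spaces $(E_y,y)$ are pairwise homeomorphic.
\end{defn}

We can now state the criterion.

\begin{thm}\label{criterion}
Let $F$ be a nearly homogeneous Boolean space such that $\Clop(F)$ is
homogeneous. Let $X$ be a space over $C$ and let $f_c:X\to F$, $c\in C$, be
continuous maps with the following properties:
\begin{itemize}
\item[(i)] $f_c$ maps $q^{-1}(c)$ bijectively onto $F$.
\item[(ii)] For every $m\in\omega$, the restriction of $f_c$ to $X|Z_m(c)$
is an $X|Z_m(c)$-twinning.
\item[(iii)] For every $a\in C$ there is an autohomeomorphism $h$ of $X$
with $q(h(x))=a+q(x)$ for all $x\in X$.
\end{itemize}
Then $X$ and $\Clop(X)$ are homogeneous, and $X$ has countable
$\pi$-character.
\end{thm}

\begin{proof}
Fix $c\in C$. Write $f:=f_c$ and $Y_m:=X|Z_m(c)$. For $y\in F$ let $x_y$ be
the point with $q(x_y)=c$ and $f(x_y)=y$. By (i) and compactness, the sets
$(X|O_m(c))\cap f^{-1}[W]$, where $m\in\omega$ and $W$ is a clopen
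neighborhood of $y$, form a base at $x_y$. For each $m$ choose a piece
$U_m^y$ of $Y_m$ with value $y$. Then $(U_m^y)_{m\in\omega}$ converges to
$x_y$. As $c$ and $y$ are arbitrary, $X$ has countable $\pi$-character.

By (iii), $X$ is a sum of $2^{m+1}$ copies of $Y_m$. By (ii), $Y_m$
includes infinitely many disjoint clopen copies of itself. So $Y_m$, and
therefore $U_m^y$, includes a clopen copy of $X$. By Lemma \ref{absorb} b),
$\Clop(X)$ is homogeneous.

By (iii) it remains to move $x_y$ to $x_{y'}$ for any $y,y'\in F$. The open
$\sigma$-compact set $F\setminus E_y$ is the union of pairwise disjoint
nonempty clopen sets $V_n$, $n<\nu$, for some $\nu\leq\omega$. The space
$F\setminus\{y\}$ is the topological sum of $E_y\setminus\{y\}$ and the
$V_n$. Hence the $V_n$ converge to $y$ if $\nu=\omega$. Put
$$Q_n:=(X|O_n(c))\cap f^{-1}[V_n]\quad\mbox{and}\quad
X^y:=X\setminus\bigcup_{n<\nu}Q_n.$$
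The $Q_n$ are clopen and pairwise disjoint, and they converge to $x_y$ if
$\nu=\omega$. So $X\setminus\{x_y\}$ is the topological sum of
$X^y\setminus\{x_y\}$ and the $Q_n$. The union of the $U_m^y$ is a clopen
copy of $\omega\times X$ in $X^y\setminus\{x_y\}$. Now Lemma \ref{absorb}
a) gives
\begin{equation}\label{cut}
(X,x_y)\cong(X^y,x_y).
\end{equation}

Let $\rho:F\to E_y$ be the retraction sending $F\setminus E_y$ to $y$. It
is continuous since $E_y$ is closed and $E_y\setminus\{y\}$ is open. Let
$f^y$ be the restriction of $\rho\circ f$ to $X^y$. Note that $f^y$ maps
$X^y\cap q^{-1}(c)$ bijectively onto $E_y$.

\begin{claim}
For every $m$, the map $f^y:X^y\cap Y_m\to E_y$ is a $Y_m$-twinning.
\end{claim}

The set $X^y\cap Y_m$ is obtained from $Y_m$ by removing the sets
$f^{-1}[V_n]$ with $n\leq m$. As pieces we take the pieces of $Y_m$ with
values in $E_y$, together with the sets $Y_m\cap f^{-1}[V_n]$ for
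$m<n<\nu$. Each of the latter sets carries a $Y_m$-twinning onto
$V_n\cong F$. By (ii) and Lemma \ref{unique}, it is homeomorphic to $Y_m$
over $Z_m(c)$. There are only countably many of these additional pieces,
and $f^y$ has the value $y$ on each of them. What is left after removing
all pieces is mapped bijectively onto $Z_m(c)\times E_y$. This proves the
claim.

Now let $\varphi:(E_y,y)\to(E_{y'},y')$ be a homeomorphism. By the claim
and Lemma \ref{unique}, there is a bijection $g:X^y\to X^{y'}$ with
$q\circ g=q$ and $f^{y'}\circ g=\varphi\circ f^y$ which maps each
$X^y\cap Y_m$ homeomorphically onto $X^{y'}\cap Y_m$. On the fiber over $c$
it is determined by the two equations, and in particular $g(x_y)=x_{y'}$.
The map $(q,f^{y'})$ separates each point of $X^{y'}$ over $c$ from all
other points of the compact space $X^{y'}$, so it generates the
neighborhoods of that point. Hence $g$ is continuous also at the points
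over $c$. Thus $(X^y,x_y)\cong(X^{y'},x_{y'})$, and (\ref{cut}) finishes
the proof.
\end{proof}

\section{An example of a homogeneous monolithic Boolean space}
We will verify monolithicity by counting traces. Let $Y$ be a Boolean space
and let $\mathcal G$ generate $\Clop(Y)$. For $D\subseteq Y$, the algebra
$\Clop(\overline D)$ is isomorphic to $\{A\cap D:A\in\Clop(Y)\}$. So $Y$ is
monolithic if and only if for every infinite $D\subseteq Y$ the members of
$\mathcal G$ have at most $|D|$ traces on $D$.

We first construct the fiber. Our alphabet $\Sigma$ is the topological sum
of the ordinal space $\omega_1$ and the countable discrete set
$\omega\times\omega\times2^{<\omega}$ of {\em triples}. Let
$K:=\Sigma\cup\{\infty\}$ be its one-point compactification. Every letter
has a {\em label}: $\ell(j,n,u):=j$ for triples and $\ell(\alpha):=\omega$
for $\alpha<\omega_1$. A {\em word} is a function $x$ from an ordinal
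$\len(x)$ to $\Sigma$. Thus $s\subseteq x$ means that $s$ is an initial
segment of $x$. Concatenation is denoted by $\frow$, and letters are
identified with words of length one.

\begin{defn}
Let $F$ consist of the words $x$ such that for every $\beta<\len(x)$ of
uncountable cofinality, the set
$$\{\xi<\beta:\ell(x(\xi))\leq\ell(x(\beta))\}$$
is bounded in $\beta$. For $s\in F$ define $p_s:F\to K$ by
$p_s(x):=x(\len(s))$ if $s\subsetneq x$, and $p_s(x):=\infty$ otherwise. We
give $F$ the topology generated by the maps $p_s$.
\end{defn}

This is a variant of the coarse wedge topology of a tree. It is generated
by the sets
$$[s,V]:=p_s^{-1}[V],\qquad s\in F,\ V\subseteq\Sigma\mbox{ compact and
open},$$
and their complements. The {\em cone} $F_s:=\{x\in F:s\subseteq x\}$ is
closed, and $F_s\setminus\{s\}$ is open. If the last letter of $s$ is a
triple, then $F_s$ is clopen.

Call $s\in F$ {\em ordinary} if $\len(s)$ is zero, a successor, or of
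cofinality $\omega$. For such $s$ we have $s\frow x\in F$ if and only if
$x\in F$, and $x\mapsto s\frow x$ is a homeomorphism from $F$ onto $F_s$.

\begin{lemma}\label{Fcompact}
All words in $F$ are shorter than $\omega_2$, and $F$ is a monolithic
Boolean space of size $2^{\aleph_1}$.
\end{lemma}

\begin{proof}
$F$ is closed under initial segments and under unions of chains. Suppose
$x\in F$ has length $\omega_2$. Let $j$ be the least label that occurs
cofinally in $x$. From some point on all labels are at least $j$. Beyond
this point there is a $\beta$ of cofinality $\omega_1$ below which $j$
occurs cofinally. This contradicts $x\in F$. As all words of length
$\omega_1$ belong to $F$, we get $|F|=2^{\aleph_1}$.

The map $x\mapsto(p_s(x))_{s\in F}$ embeds $F$ into $K^F$. For $s\in F$ let
$K_s:=\{a\in\Sigma:s\frow a\in F\}\cup\{\infty\}$. This set is closed,
since it either equals $K$ or contains no ordinals. Every point
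$(k_s)_{s\in F}$ in the image of $F$ satisfies the following closed
conditions: $k_s\in K_s$, and whenever $t\frow a\subseteq s$, either
$k_s=\infty$ or $k_t=a$. Conversely, if these conditions hold, then
$S:=\{s:k_s\neq\infty\}$ is a chain closed under initial segments, and
$(k_s)_{s\in F}$ is the image of $\bigcup_{s\in S}s\frow k_s\in F$. So $F$
is Boolean.

Let $D\subseteq F$ be infinite. Let $T$ be the set of longest common
initial segments of pairs $x,x'\in D$, where $x=x'$ is allowed. Then
$|T|=|D|$. Since the initial segments of a word are wellordered, $T$
contains the longest common initial segment of each nonempty subset of $D$.

The space $K$ is monolithic, since it has weight $\aleph_1$ and its
countable subsets have countable closures. So for each $s\in T$ the sets
$[s,V]$ have at most $|D|$ traces on $D$. Now suppose that $s\notin T$ and
$[s,V]$ meets $D$. Let $t\in T$ be the longest common initial segment of
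$D\cap F_s$. Then $s\subsetneq t$, and therefore
$[s,V]\cap D=F_t\cap D$. Altogether there are at most $|D|$ traces.
\end{proof}

\begin{lemma}\label{Fnearly}
$\Clop(F)$ is homogeneous and $F$ is nearly homogeneous.
\end{lemma}

\begin{proof}
Consider a basic neighborhood $W=\bigcap_{s\in S}p_s^{-1}[W_s]$ of a point
$y$, where $S$ is finite. Choose an ordinary $t\subseteq y$ such that every
$s\in S$ with $s\subsetneq y$ satisfies $s\subsetneq t$. If $a$ is a triple
and no member of $S$ extends $t\frow a$, then each $p_s$ with
$s\in S\setminus\{t\}$ has the constant value $p_s(y)$ on $F_{t\frow a}$.
If $t\in S$, then $t=y$, and so $W_t$ contains all but finitely many
triples. Hence $W$ includes a clopen copy $F_{t\frow a}$ of $F$.

The empty word is the only point at which $p_\emptyset$ is $\infty$. So the
cones $F_a$, $a$ a triple, converge to $\emptyset$. By Lemma \ref{absorb}
b), $\Clop(F)$ is homogeneous. For compact open $V\subseteq\Sigma$, all but
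finitely many of these cones are disjoint from $[\emptyset,V]$. Thus Lemma
\ref{absorb} a) yields
\begin{equation}\label{pointed}
(F\setminus[\emptyset,V],\emptyset)\cong(F,\emptyset).
\end{equation}

Let $E:=p_\emptyset^{-1}[\omega_1\cup\{\infty\}]
=\{\emptyset\}\cup\bigcup_{\alpha<\omega_1}F_\alpha$. We find sets $E_y$ as
required with $(E_y,y)\cong(E,\emptyset)$.

If $y$ is ordinary, let $E_y:=\{y\frow x:x\in E\}$. This set is closed, and
$E_y\setminus\{y\}=p_y^{-1}[\omega_1]$ is open. Every letter is a
$G_\delta$-point of $K$. Hence $F_s$ is a $G_\delta$-set for $s$ of
successor length, and so for all ordinary $s$. As $F_y\setminus E_y$ is a
countable union of cones, $F\setminus E_y$ is $\sigma$-compact.

Now suppose that $\len(y)$ has cofinality $\omega_1$. Let
$E_y:=p_y^{-1}(\infty)=(F\setminus F_y)\cup\{y\}$. Again $E_y$ is closed,
$E_y\setminus\{y\}$ is open, and $F\setminus E_y$ is a countable union of
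cones. Choose a continuous, strictly increasing sequence
$(s_\alpha)_{\alpha<\omega_1}$ of ordinary words with $s_0=\emptyset$ and
union $y$. Choose compact open sets $V_\alpha\subseteq\Sigma$ with
$y\in U_\alpha:=[s_\alpha,V_\alpha]$. Then
$F_{s_{\alpha+1}}\subseteq U_\alpha\subseteq
F_{s_\alpha}\setminus\{s_\alpha\}$. The sets
$$H_\alpha:=\Bigl(F\cap\bigcap_{\beta<\alpha}U_\beta\Bigr)\setminus
U_\alpha,\qquad\alpha<\omega_1,$$
partition $F\setminus F_y$, and $s_\alpha\in H_\alpha$. If $\alpha$ is zero
or a successor, then $H_\alpha$ is clopen, and we fix a homeomorphism
$\varphi_\alpha:H_\alpha\to F$. If $\alpha$ is a limit, then
$H_\alpha=F_{s_\alpha}\setminus U_\alpha$ is closed and
$H_\alpha\setminus\{s_\alpha\}$ is open. In this case (\ref{pointed})
provides a homeomorphism $\varphi_\alpha:H_\alpha\to F$ with
$\varphi_\alpha(s_\alpha)=\emptyset$.

Define a bijection $\Phi:E_y\to E$ by $\Phi(y):=\emptyset$ and
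$\Phi(x):=\alpha\frow\varphi_\alpha(x)$ for $x\in H_\alpha$. The map
$p_\emptyset\circ\Phi$ is continuous, since the preimage of
$\{\beta:\beta\leq\alpha\}$ is $F\setminus U_\alpha$. The preimage of
$[\alpha\frow t,V]$ under $\Phi$ is the preimage of $[t,V]$ under
$\varphi_\alpha$. This is a clopen subset of $H_\alpha$ which misses
$s_\alpha$ if $\alpha$ is a limit. So it is clopen in $F$. The remaining
coordinates are constant on $E$. Hence $\Phi$ is a homeomorphism.
\end{proof}

The labels serve to make $F$ a duplicate of itself. We call the letters
$\zl{n,u}:=(0,n,u)$ {\em zero letters}. Let $b:\Sigma\to\Sigma$ fix the
ordinals and send $(j,n,u)$ to $(j+1,n,u)$. We apply $b$ to words letter by
letter. Since $b$ preserves the order of the labels, it maps $F$
bijectively onto the set of words in $F$ without zero letters. For
$x\in F$ let $\pi(x)$ be the word $v\in F$ such that $b(v)$ is the longest
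initial segment of $x$ without zero letters. Then
\begin{equation}\label{pi}
\pi^{-1}\bigl[[t,V]\bigr]=[b(t),b[V]]\quad\mbox{and}\quad
\pi^{-1}(v)=\{b(v)\}\cup\bigcup_{i}F_{b(v)\frow i},
\end{equation}
where $i$ ranges over the zero letters.

Let $\depth(x)$ be the order type of the set of positions at which $x$ has
a zero letter. Observe that if $x\in F$ has countable depth, then
$x\frow i\in F$ for every zero letter $i$, even if $x$ is not ordinary. In
particular, all the cones in (\ref{pi}) exist. Let $\mathcal A$ be the
subalgebra of $\Clop(F)$ generated by the sets $[s,V]$ with
$\depth(s)<\omega^\omega$. Here and below, powers of $\omega$ are ordinal
powers.

We now define maps which approximate the identity of $F$ and resemble
$\pi$. Put
$$\theta_m:=\omega^{m+1}\quad\mbox{and}\quad
L_m:=\{y\in F:\depth(y)=\theta_m\}.$$
Let $r_m(z)$ be the longest initial segment of $z$ of depth at most
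$\theta_m$. The words of depth greater than $\theta_m$ are partitioned into
the cones $F_{y\frow i}$, where $y\in L_m$ and $i$ is a zero letter, and
$r_m$ has the value $y$ on $F_{y\frow i}$.

Let $d:=\zl{0,\emptyset}$, and let $d^\eta$ be the word consisting of
$\eta$ letters $d$. For $c\in C$ let $w_c$ be the word of length
$\omega+1$ given by
$$w_c:=\bigl((1,0,c\restriction k)\bigr)_{k\in\omega}\frow d.$$

\begin{defn}
For $c\in C$ and $m\in\omega$ define $\tau_{c,m}:F\to F$ by the following
rules.
\begin{itemize}
\item[(R1)] If $z=y\frow\zl{2n+1,u}\frow w_c\frow v$ with $y\in L_m$, then
$\tau_{c,m}(z):=y\frow\zl{n,u}\frow\pi(v)$.
\item[(R2)] If $z\supseteq y\frow d$ with $y\in L_m$, and
$y=x\frow\zl{k,u}\frow d^{\theta_m}$ with $k>m$, then $\tau_{c,m}(z):=x$.
\item[(R3)] In all other cases, $\tau_{c,m}(z):=r_m(z)$.
\end{itemize}
\end{defn}

In (R1) and (R2) we have $y=r_m(z)$. In (R2), $\zl{k,u}$ is the last letter
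of $y$ different from $d$. So the rules are unambiguous. Since $\theta_m$
is indecomposable, $x\frow\zl{k,u}\frow d^{\theta_m}$ belongs to $L_m$ if
and only if $\depth(x)<\theta_m$.

\begin{lemma}\label{tau}
Let $c\in C$.
\begin{itemize}
\item[a)] If $W\in\Clop(F)$, then $\tau_{c,m}^{-1}[W]\in\mathcal A$ for all
$m$.
\item[b)] If $W\in\mathcal A$, then $\tau_{c,m}^{-1}[W]=W$ for all
sufficiently large $m$.
\item[c)] Suppose that $s\in F$ ends with a zero letter and
$\depth(s)<\omega^\omega$. If $m$ is sufficiently large, then
$\tau_{c,m}(s\frow z)=s\frow\tau_{c,m}(z)$ for all $z\in F$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\tau:=\tau_{c,m}$. For a) and b) it suffices to consider generators
$W=[s,V]$.

Suppose first that $\depth(s)<\theta_m$. Rules (R1) and (R3) do not change
the value of $p_s$. Rule (R2) replaces $z$ by an initial segment $x$, so it
cannot move a point into $W$. If it moves $z$ out of $W$, then
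$x\subseteq s\subsetneq z$, and hence
\begin{equation}\label{bad}
s=x\mbox{ and }\zl{k,u}\in V,\qquad\mbox{or}\qquad
s=x\frow\zl{k,u}\frow d^\eta\mbox{ for some }\eta.
\end{equation}
Let $J$ be the set of all $(x,k,u)$ with $k\geq1$ that satisfy (\ref{bad}).
This set does not depend on $m$. It is finite, because $V$ contains only
finitely many triples and the second alternative holds for at most one
$(x,k,u)$. We obtain $\tau^{-1}[W]$ from $W$ by removing the cones of the
words $x\frow\zl{k,u}\frow d^{\theta_m+1}$ with $(x,k,u)\in J$ and $k>m$.
These cones belong to $\mathcal A$, and for large $m$ there are none. This
shows b), and it shows a) in the present case.

Now let $\depth(s)=\theta_m$. If $V$ contains no zero letter, then
$\tau^{-1}[W]=W$. If $V=\{\zl{n,u}\}$, then $\tau^{-1}[W]$ is the cone of
$s\frow\zl{2n+1,u}\frow w_c$, which belongs to $\mathcal A$. Every $V$ is a
finite union of sets of these two kinds.

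Finally, if $\depth(s)>\theta_m$, write $s=y\frow\zl{n,u}\frow t$ with
$y\in L_m$. Only (R1) produces extensions of $s$. By (\ref{pi}),
$$\tau^{-1}[W]=[\,y\frow\zl{2n+1,u}\frow w_c\frow b(t),\ b[V]\,].$$
The word on the right has depth $\theta_m+2$. This finishes the proof of
a).

For c), let $m$ be so large that $\depth(s)<\theta_m$ and $s$ is not of the
form $x\frow\zl{k,u}\frow d^\eta$ with $k>m$. We have
$\depth(s)+\theta_m=\theta_m$. Hence $r_m(s\frow z)=s\frow r_m(z)$, and
$s\frow y\in L_m$ if and only if $y\in L_m$. So (R1) applies to $s\frow z$
exactly if it applies to $z$. The same is true for (R2), since by the
choice of $m$ the word $x$ in an application of (R2) to $s\frow z$ must
extend $s$. For each of the three rules, the value at $s\frow z$ is $s$
followed by the value at $z$.
\end{proof}

\begin{defn}
Let $X$ be the set $C\times F$ and let $q:X\to C$ be the projection. For
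$c\in C$ define $f_c:X\to F$ by
$$f_c(c,z):=z\quad\mbox{and}\quad
f_c(c',z):=\tau_{c,m}(z)\mbox{ for }c'\in Z_m(c).$$
Let $\mathcal B_0$ be the algebra of subsets of $X$ generated by the sets
$O\times W$ with $O\in\Clop(C)$ and $W\in\mathcal A$. Let $\mathcal B$ be
generated by $\mathcal B_0$ and the sets $f_c^{-1}[W]$ with $c\in C$ and
$W\in\Clop(F)$. We give $X$ the topology with base $\mathcal B$.
\end{defn}

The maps $q$ and $f_c$ are continuous by definition. The words $w_c$ were
put into (R1) for the sake of the next lemma. They ensure that each point
of $X$ is sent to depth $\omega^\omega$ or beyond by only countably many of
the maps $f_c$.

\begin{lemma}\label{Xcompact}
$X$ is a monolithic Boolean space.
\end{lemma}

\begin{proof}
By Lemma \ref{tau} a) and b), the following hold for all $c\in C$.
\begin{itemize}
\item[($\alpha$)] If $W\in\Clop(F)$, then
$f_c^{-1}[W]\cap(X|Z_m(c))\in\mathcal B_0$ for all $m$.
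\item[($\beta$)] If $W\in\mathcal A$, then $f_c^{-1}[W]$ and $C\times W$
agree on $X|O_m(c)$ for some $m$.
\end{itemize}
It follows that for every $c\in C$, each $A\in\mathcal B$ agrees on some
$X|O_m(c)$ with a set $f_c^{-1}[W]$, where $W\in\Clop(F)$. For
$A\in\mathcal B_0$ this is due to ($\beta$). For $A=f_{c'}^{-1}[W']$ with
$c'\neq c$, apply ($\alpha$) to $c'$ first.

Let $\mathcal F$ be an ultrafilter on the set $X$. Let $c$ be its limit
under $q$ and let $z$ be its limit under $f_c$. For $A$ and $W$ as above,
$$A\in\mathcal F\iff f_c^{-1}[W]\in\mathcal F\iff z\in W\iff(c,z)\in A.$$
So $\mathcal F$ converges to $(c,z)$. As $q$ and the $f_c$ separate points,
$X$ is Boolean and $\Clop(X)=\mathcal B$.

Let $D\subseteq X$ be infinite. Since $F$ is monolithic, the members of
$\mathcal B_0$ have at most $|D|$ traces on $D$. For the same reason, for
each single $c$ the sets $f_c^{-1}[W]$ have at most $|D|$ traces on $D$.

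Let $C_D$ be the set of all $c\in C$ such that $f_c$ sends some point of
$D$ to a word of depth at least $\omega^\omega$. If $(c',z)$ is such a
point, then either $c=c'$, or for some $m$ the value $\tau_{c,m}(z)$ is
given by (R1). For fixed $z$ and $m$ the latter happens for at most one
$c$. Hence $|C_D|\leq|D|$.

It remains to consider the sets $f_c^{-1}[W]$ with $c\notin C_D$ and
$W=[s,V]$. If $\depth(s)\geq\omega^\omega$, then such a set misses $D$.
Otherwise it belongs to $\mathcal B_0$, by ($\alpha$) and ($\beta$). So the
generators of $\mathcal B$ have at most $|D|$ traces on $D$.
\end{proof}

\begin{lemma}\label{twinning}
For all $c\in C$ and $m\in\omega$, the map $(c',z)\mapsto\tau_{c,m}(z)$
from $X$ to $F$ is an $X$-twinning.
\end{lemma}

\begin{proof}
The map is continuous by Lemma \ref{tau} a). We first collect some copies
of $X$.

\begin{claim}\label{copies}
Suppose that $s\in F$ ends with a zero letter and
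$\depth(s)<\omega^\omega$. Then $C\times F_s$ and
$C\times(F_s\setminus F_{s\frow w_c})$ are clopen in $X$ and homeomorphic
to $X$ over $C$.
\end{claim}

Both sets belong to $\mathcal B_0$. Consider the bijection
$\sigma:X\to C\times F_s$ with $\sigma(e,z):=(e,s\frow z)$. Let $e\in C$.
By Lemma \ref{tau} c), there is an $n$ such that
$f_e(\sigma(x))=s\frow f_e(x)$ for all $x\in X|O_n(e)$. The neighborhoods
of the points over $e$ are generated by $q$ and $f_e$. So $\sigma$ is
continuous at the points over $e$. Thus $\sigma$ is a homeomorphism.

By (\ref{pi}) and what we have just shown, $(e,z)\mapsto\pi(z)$ is an
$X$-twinning whose pieces are the sets $C\times F_{b(v)\frow i}$. One of
these pieces is $C\times F_{w_c}$. After removing it we still have an
$X$-twinning. By Lemma \ref{unique}, $C\times(F\setminus F_{w_c})$ is
homeomorphic to $X$ over $C$. Applying $\sigma$ finishes the proof of the
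claim.

As pieces for $\tau_{c,m}$ we take the sets $C\times W$ with $W$ from the
following list. Here $y\in L_m$, $n\in\omega$ and $u\in2^{<\omega}$.
\begin{enumerate}
\item $W=F_{y\frow\zl{2n,u}}$. If (R2) applies to this cone, then the value
of $\tau_{c,m}$ is the word $x$ given there. Otherwise the value is $y$.
\item $W=F_s\setminus F_{s\frow w_c}$ for $s=y\frow\zl{2n+1,u}$. The value
is $y$.
\item $W=F_{s\frow w_c\frow b(v)\frow i}$ for $s=y\frow\zl{2n+1,u}$,
$v\in F$ and a zero letter $i$. The value is $y\frow\zl{n,u}\frow v$.
\end{enumerate}
These sets are pairwise disjoint, and (T1) holds by Claim \ref{copies}.

To check (T2), let $x\in F$. If $\depth(x)<\theta_m$, then $x$ is the value
on exactly the cones of the words $x\frow\zl{k,u}\frow d^{\theta_m+1}$ with
$k>m$. If $x\in L_m$, then $x$ is the value on all pieces of type (2) with
$y=x$, and otherwise only on pieces of type (1) with $y=x$. If
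$\depth(x)>\theta_m$, then $x=y\frow\zl{n,u}\frow v$ for unique $y\in L_m$,
$n$, $u$ and $v$, and $x$ is the value on one piece of type (3) for each
$i$. In all cases there are exactly $\aleph_0$ pieces with value $x$.

The words not covered by the list are those of depth at most $\theta_m$ and
those of the form $y\frow\zl{2n+1,u}\frow w_c\frow b(v)$ with $y\in L_m$.
The former are fixed by $\tau_{c,m}$. The latter are sent to the words
$y\frow\zl{n,u}\frow v$, and thus bijectively onto the words of depth
greater than $\theta_m$. This shows (T3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{Xcompact}, $X$ is a monolithic Boolean space. We check the
assumptions of Theorem \ref{criterion}. Those on $F$ hold by Lemmas
\ref{Fcompact} and \ref{Fnearly}. Condition (i) is clear, and (ii) follows
by restricting the twinning of Lemma \ref{twinning} to $X|Z_m(c)$.

For (iii), let $a\in C$ act on $\Sigma$ by fixing the ordinals and sending
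$(j,n,u)$ to $(j,n,u+(a\restriction|u|))$. Applied letter by letter, this
gives an autohomeomorphism $z\mapsto a\cdot z$ of $F$. It preserves depths,
commutes with $\pi$ and all $r_m$, fixes $d$, and sends $w_c$ to $w_{a+c}$.
Therefore $\tau_{a+c,m}(a\cdot z)=a\cdot\tau_{c,m}(z)$. Let
$h(e,z):=(a+e,a\cdot z)$. Then $h$ preserves $\mathcal B_0$, and
$f_{a+c}(h(x))=a\cdot f_c(x)$ for all $c\in C$ and $x\in X$. So $h$
preserves $\mathcal B$ and is an autohomeomorphism of $X$ as in (iii).

By Theorem \ref{criterion}, $X$ and $\Clop(X)$ are homogeneous and $X$ has
countable $\pi$-character.

Fix $c\in C$. The map $f_c$ sends the fiber $\{c\}\times F$
homeomorphically onto $F$, so this fiber is a retract of $X$. In $F$, the
empty word and the one-letter words $\alpha<\omega_1$ form a copy of
$\omega_1+1$. We retract $F$ onto it by sending $x$ to its first letter if
that is an ordinal, and to $\emptyset$ otherwise. Thus $\omega_1+1$ is a
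retract of $X$. The neighborhoods of $(c,\emptyset)$ are generated by $q$
and $p_\emptyset\circ f_c$. So this point, and hence every point, has
character $\aleph_1$. Finally, $|X|=2^{\aleph_1}$, and the sets
$C\times F_{b(v)\frow d}$, $v\in F$, are $2^{\aleph_1}$ pairwise disjoint
nonempty clopen subsets of $X$.
\end{proof}

The algebra $B:=\Clop(X)$ has the properties listed in the abstract, since
its $\sigma$-centered quotients correspond to the separable closed
subspaces of $X$. We do not know whether a homogeneous monolithic compact
space can have character greater than $\aleph_1$.

\end{document}
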